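\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conjecture}[prop]{Conjecture}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title{What Whitehead Doubles Remember}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Whitehead double of a non-slice knot is expected never to be smoothly slice, although it is always topologically slice. We show that, in the smooth category, doubles remember the classical signatures of the companion. If the Levine--Tristram signature function of $K$ is negative somewhere, then the positive Whitehead doubles of all large multiples of $K$ are non-slice, and they generate a subgroup of infinite rank in the concordance group. This proves a stable form of the conjecture for every knot of infinite algebraic concordance order. The same method shows that the $1/n$-surgeries on such a knot generate a subgroup of infinite rank in the homology cobordism group, and that a large class of satellite operators is rank-expanding. Finally, we disprove the analogous conjecture for slice disks, due to Guth, Hayden, Kang, and Park.
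\end{abstract}
\maketitle

\section{Introduction}

Let $\Wh(K)$ be the positive untwisted Whitehead double of a knot $K$. A slice disk $D$ for $K$ determines a slice disk $\Wh(D)$ for $\Wh(K)$, and doubling descends to a function on the smooth concordance group $\mathcal C$. In the topological category this function is zero, by Freedman's theorem \cite{FQ}. We ask how much of the companion survives in the smooth category, first for knots and then for disks.

\subsection{Satellite operators}
For knots, the expected answer is the following.

\begin{conjecture}[{\cite[Problem 1.38]{Kirby}}]\label{conj:knots}
If $\Wh(K)$ is slice, then $K$ is slice.
\end{conjecture}

The known cases rest on smooth invariants of $K$. Hedden \cite{Hedden} showed that $\Wh(K)$ is not slice when $\tau(K)>0$, and there are related results using correction terms \cite{MO}, Khovanov homology \cite{LZ}, and instantons \cite{HK12,NST}. The signature of $K$ enters for families such as alternating knots, where it agrees with a smooth invariant. The conjecture predicts much more: doubling should preserve even the algebraic obstructions to sliceness, which it erases topologically. We prove this for all signatures, after passing to multiples of $K$.

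\begin{mainthm}\label{thm:main}
Suppose that the Levine--Tristram signature function of $K$ takes a negative value. Then $\Wh(mK)$ has infinite order in $\mathcal C$ for all sufficiently large $m$, and these knots generate a subgroup of infinite rank.
\end{mainthm}

\begin{cor}\label{cor:stable}
If $K$ has infinite order in the algebraic concordance group, then the knots $\Wh(mK)$, $m\in\Z$, generate a subgroup of infinite rank in $\mathcal C$. In particular, they are not all slice.
\end{cor}

\begin{cor}\label{cor:finite}
Let $G\subset\mathcal C$ be a finitely generated subgroup. The elements of $G$ whose positive and negative Whitehead doubles are both slice represent only finitely many algebraic concordance classes.
\end{cor}

For instance, positive torus knots are independent in the algebraic concordance group \cite{Lith}. So in a group generated by finitely many of them, all but finitely many elements have a non-slice Whitehead double.

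For a specific example, take $K=T_{2,5}\#-2T_{2,3}$. Its multiples are alternating and have ordinary signature zero, so $\tau$, $s$, and $V_0$ vanish on all of them. However, $\sigma_K(e^{2\pi ix})$ equals $-2$ for $\frac1{10}<x<\frac16$ and $+2$ for $\frac16<x<\frac3{10}$. Hence both doubles of $mK$ have infinite order when $|m|$ is large.

Multiples are unnecessary if the clasp may be twisted. Let $\Wh_n$ be the doubling pattern with $n\ge1$ positive full twists in its clasp, so that $\Wh_1=\Wh$. These belong to Levine's family of doubling operators \cite{ALevine}, and every $\Wh_n(K)$ has trivial Alexander polynomial.

\begin{mainthm}\label{thm:surgery}
Suppose that the signature function of $K$ takes a negative value. Then for all sufficiently large $n$, the knot $\Wh_n(K)$ has infinite order in $\mathcal C$ and the manifold $S^3_{1/n}(K)$ has infinite order in the homology cobordism group. Each of the two families generates a subgroup of infinite rank.
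\end{mainthm}

For positive torus knots, independence of the surgeries is Furuta's theorem \cite{Furuta}. It was extended in \cite{NST,BS,DISST} under Floer-theoretic hypotheses on $K$. The closest of these results is in \cite{DISST}, and combines the ordinary signature with a lower bound on a Chern--Simons type invariant. The hypothesis of Theorem~\ref{thm:surgery} can be read from a Seifert matrix.

A pattern $P$ is \emph{rank-expanding} if the knots $P(mK)$ generate a subgroup of infinite rank for some $K$. Hedden and Pinz\'on-Caicedo \cite{HP} conjectured that every non-constant operator of winding number zero is rank-expanding. They proved the weaker statement that its image has infinite rank when $\ell(P)\ne0$. Here $\ell(P)\in\Q$ is the linking number of the two lifts of the axis of $P$ to the branched double cover of $P(U)$. Dai, Hedden, Mallick, and Stoffregen \cite{DHMS} proved rank expansion for those patterns of this kind that have proper rational unknotting number one. We remove that restriction.

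\begin{mainthm}\label{thm:patterns}
Every winding number zero pattern $P$ with $\ell(P)\ne0$ is rank-expanding.
\end{mainthm}

\subsection{A signature inequality}
These results follow from a version of the Murasugi--Tristram inequality. The classical inequality requires the homology class of the surface to be divisible by the order of $\omega$. Ours has no divisibility hypothesis.

Call a compact connected oriented $4$-manifold $Z$ \emph{negative} if $H_1(Z;\Z/2)=0$, $b^+(Z)=0$, and its boundary components are rational homology spheres.

\begin{mainthm}\label{thm:ineq}
Fix a finite set $\cK$ of knots, a finite set $\cY$ of oriented rational homology spheres, and an integer $s\ge1$. Let $\omega=e^{4\pi i\alpha}$, where $0<\alpha\le\frac14$ and $s\alpha<2$, and assume that $\Delta_K(\omega)\ne0$ for all $K\in\cK$. Then there is a constant $C$ with the following property.

Let $S$ be a connected oriented surface of genus $g$, properly embedded in a negative $4$-manifold $Z$, with $S\cdot S=-s$. Suppose that $\partial(Z,S)$ consists of pairs $(S^3,K_1),\dots,(S^3,K_m)$ with $K_i\in\cK$, together with any number of pairs $(Y,\varnothing)$ with $Y\in\cY$. Then
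\[
-\sum_{i=1}^m\sigma_{K_i}(\omega)\le 2g+C.
\]
\end{mainthm}

The point is that $C$ does not depend on the number of boundary components. The proof follows the strategy of Fintushel--Stern \cite{FS} and Furuta \cite{Furuta}, using the singular instantons of Kronheimer--Mrowka \cite{KM93}. As in \cite{Ech,DS,Imori}, signatures determine the dimension of a moduli space. In the original arguments the energy is so small that the moduli space is compact. Ours need not be compact, but its energy stays fixed as its dimension grows. Thus an instanton can lose energy along only boundedly many ends at once, and we show that this is enough.

\subsection{Doubled disks}
Guth, Hayden, Kang, and Park proposed a counterpart of Conjecture~\ref{conj:knots} one dimension up.

\begin{conjecture}[{\cite[Conjecture 1.2]{GHKP}}]\label{conj:disks}
If $D$ and $D'$ are slice disks for the same knot and $\Wh(D)$ is isotopic to $\Wh(D')$, then $D$ is isotopic to $D'$.
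\end{conjecture}

They proved that disks distinguished by knot Floer homology have distinct doubles, and further evidence appears in \cite{DMT,Sano}. Maps of this type are often insensitive to tubing a surface to a sphere, as exploited in \cite{Zemke}. We show that the doubles themselves are insensitive to it.

\begin{mainthm}\label{thm:disks}
Let $P$ be an unknotted pattern of winding number zero. If $D'$ is obtained by tubing a slice disk $D$ to a $2$-sphere in $B^4\setminus D$, then $P(D)$ and $P(D')$ are isotopic.

Consequently, Conjecture~\ref{conj:disks} fails for every slice knot. It remains false if disks are considered up to connected sum with $2$-knots.
\end{mainthm}

Two limitations should be stated. First, we do not settle Conjecture~\ref{conj:knots}. The constant $C$ is not effective, and we say nothing about the positive double of the left-handed trefoil, which is slice in definite manifolds of both signs. Second, our counterexamples to Conjecture~\ref{conj:disks} involve non-ribbon disks, so they leave its restriction to ribbon disks open.

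\subsection{Conventions}
Manifolds and embeddings are smooth, and isotopies of disks fix the boundary. The unknot is $U$, the reverse of $K$ is $K^r$, its concordance inverse is $-K$, and its exterior is $E(K)$. The signature function $\sigma_K$ is evaluated only away from roots of $\Delta_K$, and $\sigma_{T_{2,3}}(-1)=-2$. Self-intersections of surfaces with boundary are computed by capping off with Seifert surfaces.

\section{Preliminaries}

\subsection{Infection and branched covers}
Let $L$ be a framed oriented link in a $3$-manifold $Y$, and let $J$ be a knot. Form $Y(L;J)$ by replacing a neighborhood of each component of $L$ with $E(J)$, so that the meridian of $J$ is glued to the framing curve and the longitude of $J$ to the meridian. Equivalently, perform surgery on $L$ and on a $0$-framed meridian of each component, tied into the knot $J$.

If $P$ has winding number zero, then its axis lifts to a framed link $\eta_1\cup\eta_2$ in $Y_0=\Sigma_2(P(U))$, and
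\[
\Sigma_2(P(J))=Y_0(\eta_1\cup\eta_2;J).
\]
The framing of each $\eta_i$ has rational self-linking number $-\ell(P)$. For the doubling patterns one has
\begin{equation}\label{eq:cover}
\Sigma_2(\Wh_n(J))=S^3_{1/2n}(J\#J^r);
\end{equation}
see \cite{MO} and \cite[\S6]{GHKP}. Recall that $\Sigma_2$ is a homomorphism from $\mathcal C$ to the $\Z/2$-homology cobordism group $\Theta^3_{\Z/2}$.

\subsection{Negative cobordisms}
A \emph{negative cobordism} will mean a cobordism between rational homology spheres that is built from $2$-handles and has $b^+=0$. We say that $M$ \emph{bounds modulo $\cY$} if there is a negative $4$-manifold whose boundary consists of $M$ and any number of copies of members of $\cY$. This property passes from $M$ to $M'$ along a negative cobordism.

\begin{lemma}\label{lem:indep}
Let $M_1,M_2,\dots$ be $\Z/2$-homology spheres, each with a negative cobordism to a fixed manifold $Y_0$. Suppose that, for every finite set $\cY$, only finitely many $M_i$ bound modulo $\cY$. Then all but finitely many $M_i$ have infinite order in $\Theta^3_{\Z/2}$, and a subsequence is linearly independent.
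\end{lemma}

\begin{proof}
Suppose that $M_{i_1},\dots,M_{i_r}$ have been chosen, where $r\ge0$. Put $\cY=\{Y_0,\pm M_{i_1},\dots,\pm M_{i_r}\}$, and let $M_i$ be any term that does not bound modulo $\cY$.

Suppose there were a relation $aM_i+\sum a_jM_{i_j}=0$ with $a>0$. Attach $3$-handles to the corresponding $\Z/2$-homology ball to separate the summands of its boundary. Then glue the cobordism to $Y_0$ onto $a-1$ of the copies of $M_i$. The result shows that $M_i$ bounds modulo $\cY$, a contradiction. The case $r=0$ gives the first claim, and induction gives the second.
\end{proof}

The next lemma is a variant of the subadditivity result of Owens and Strle \cite{OS}.

\begin{lemma}\label{lem:sum}
For every knot $J$ and every $n\ge1$, there is a negative cobordism from $\#^nS^3_{1/n}(J)$ to $S^3_1(nJ)$.
\end{lemma}

\begin{proof}
Let $L_0$ be the $n$-component unlink with all framings $-n$. Slam dunks give $S^3(L_0;J)=\#^nS^3_{1/n}(J)$. Let $L_1$ consist of $n$ parallel copies of the $(-1)$-framed unknot. Infection by $J$ along $n$ parallel copies of a framed knot is infection by $nJ$ along that knot, so $S^3(L_1;J)=S^3_1(nJ)$.

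The link $L_1$ is the closure of a negative full twist. Changing one crossing between each pair of components makes the diagram layered, and hence gives an unlink. So $L_1$ is obtained from the unlink by $\binom n2$ changes of a positive crossing to a negative one. Each is realized by $(-1)$-surgery on a circle linking the two components involved $+1$ and $-1$ times, and each raises both of their framings by one. The framings therefore go from $-n$ to $-1$, as required.

Attach $2$-handles to $S^3(L_0;J)$ along these circles. The meridians of $L_0$ bound surfaces inside the copies of $E(J)$, so the circles have the same linking matrix in $S^3(L_0;J)$ as in $S^3$. This matrix is $-I$.
\end{proof}

\section{Gauge Theoretic Background}\label{sec:gauge}

\subsection{Singular connections}
Let $(Z,S)$ be as in Theorem~\ref{thm:ineq}. Since signatures are locally constant, we may move $\alpha$ slightly and assume that $\alpha=a/\nu<\frac14$ with $\nu$ odd.

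Regard $Z$ as an orbifold with isotropy $\Z/\nu$ along $S$. We use smooth connections in orbifold $SU(2)$ bundles on which a generator of the isotropy acts by $\operatorname{diag}(e^{2\pi i\alpha},e^{-2\pi i\alpha})$. These are the singular connections of \cite{KM93} with holonomy parameter $\alpha$. An \emph{instanton} is an anti-self-dual connection. Its energy $\cE$ is normalized so that the standard instanton on $S^4$ has energy one.

Call the orbifolds $(S^3,K)$ with $K\in\cK$, and the manifolds in $\cY$, the \emph{models}. Fix a metric on each model once and for all, and attach the corresponding cylindrical end $[0,\infty)\times N$ to each boundary component $N$ of $Z$.

Each model has a preferred flat connection $\theta$. On $Y\in\cY$ it is the trivial connection. On $(S^3,K)$ it is the abelian connection, whose adjoint bundle is $\R\oplus\C_\omega$. In both cases $H^1(N;\operatorname{ad}\theta)=0$, because $b_1(Y)=0$ and $\Delta_K(\omega)\ne0$. In particular, $\theta$ is isolated among flat connections. We make no assumption about the other flat connections.

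Let $F_i\subset B^4$ be a pushed-in Seifert surface for $K_i$, of genus $g_i$. Gluing the pairs $-(B^4,F_i)$ to $(Z,S)$ gives a pair $(\widehat Z,\widehat S)$, where $\widehat S$ is closed of genus $\widehat g=g+\sum g_i$. The connection $\theta$ extends flatly over these caps. So a connection on $Z$ with limit $\theta$ on every end has an instanton number $k$ and a monopole number $l$.

\subsection{Moduli spaces}
We use the following four standard facts. Singular instantons on manifolds with cylindrical ends are developed in \cite{KM11}, and for general $\alpha$ in \cite{Ech,Imori}.

\smallskip
\noindent\textbf{(G1) Energy and index} \cite{KM93}. An instanton with limit $\theta$ on every end has energy $k+2\alpha l-\alpha^2S\cdot S$. On $(\widehat Z,\widehat S)$, the deformation operator $d_A^*\oplus d_A^+$ has index
\[
8k+4l-3-(2\widehat g-2).
\]
We use small positive exponential weights, for which rational homology sphere ends with trivial limits contribute no correction \cite[Proposition 2.6]{HK11}.

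\smallskip
\noindent\textbf{(G2) Compactness} \cite{KM93}, \cite[\S2.7]{KM11}. A sequence of instantons of bounded energy has a subsequence that converges locally, up to gauge, away from finitely many bubble points. A bubble off $S$ has energy at least one. A bubble on $S$ has charges $(k,l)\ne(0,0)$ with $k\ge0$ and $k+l\ge0$, so its energy is
\[
(1-2\alpha)k+2\alpha(k+l)\ge2\alpha.
\]
Hence, under an energy bound smaller than $2\alpha$, a subsequence converges in $C^\infty_{\mathrm{loc}}$.

\smallskip
\noindent\textbf{(G3) Decay} \cite[Chapter 4]{Don}, \cite{MMR}. There is $\hbar>0$ with the following property, for every model $N$. An instanton $A$ on $[0,\infty)\times N$ with limit $\theta$ and energy at most $\hbar$ has a gauge in which $A-\theta$ and its derivatives decay exponentially on $[1,\infty)\times N$, with constants independent of $A$.

Indeed, small energy forces $A$ to be close to a flat connection on each unit band. Since $\theta$ is isolated, $A$ is close to $\theta$ on every band, and the usual estimate at a nondegenerate flat connection applies.

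\smallskip
\noindent\textbf{(G4) Local structure} \cite{FU,KM93}, \cite[\S2]{HK11}. For a generic choice of metric in a ball in $Z\setminus S$, the non-flat irreducible instantons are cut out transversely. The possible exceptions in this theorem are connections whose adjoint bundle has a nontrivial parallel real line subbundle. They do not occur here, because $\nu$ is odd and $H^1(Z;\Z/2)=0$.

Suppose that the index is $2n+1\ge1$. After a perturbation supported near a reducible instanton, that instanton has a neighborhood which is a cone on $\C P^n$. The irreducible connections carry the $SO(3)$ base point bundle $\mathbb E$, and $w_2(\mathbb E)^n$ evaluates to $1$ on the link of the cone \cite[\S9]{FS}.

\section{Signatures in definite four-manifolds}

In this section we prove Theorem~\ref{thm:ineq}. Let $\cM$ be the moduli space of instantons on $Z$ with limit $\theta$ on every end and $k=l=0$. By (G1), their energy is
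\[
\kappa=s\alpha^2<2\alpha.
\]

\begin{lemma}\label{lem:dim}
The space $\cM$ contains an odd number of reducibles, and its expected dimension is
\[
-1-2g-\sum_i\sigma_{K_i}(\omega).
\]
\end{lemma}

\begin{proof}
A reducible instanton preserves a splitting $L\oplus L^{-1}$. The summands have different isotropy weights along the connected surface $S$, so they are canonically ordered. Write the orbifold Chern class of $L$ as $c+\alpha\operatorname{PD}[S]$. Here $c\in H^2(Z;\Z)$ restricts to zero on $\partial Z$.

Since $b_1(Z)=b^+(Z)=0$, each such $c$ gives exactly one reducible instanton, with $k=-c^2$ and $l=-c\cdot S$. By definiteness, $k=l=0$ exactly when $c$ is torsion. So the reducibles in $\cM$ correspond to a subgroup of the torsion of $H^2(Z;\Z)$, which has odd order.

At a reducible, the deformation operator is the sum of a real operator of index $-1$ and a complex operator with coefficients in $L^2$. Let $I(Z)$ denote the complex index of the latter. By (G1),
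\[
-1+2I(\widehat Z)=-1-2\widehat g,
\]
so $I(\widehat Z)=-g-\sum g_i$.

On $(B^4,F_i)$, the bundle $L^2$ is flat. Its cohomology is an eigenspace in the cohomology of the $\nu$-fold cyclic branched cover. This eigenspace is concentrated in degree two, has dimension $2g_i$, and has signature $\sigma_{K_i}(\omega)$ \cite{Viro}. On the oppositely oriented cap, the complex index is therefore
\[
-b^+=-\bigl(g_i-\tfrac12\sigma_{K_i}(\omega)\bigr).
\]
The coefficient system $\C_\omega$ is acyclic on the orbifold $(S^3,K_i)$, so complex indices add when the caps are glued on. Thus $I(Z)=-g-\frac12\sum\sigma_{K_i}(\omega)$, and the total index is $-1+2I(Z)$.
\end{proof}

To control the ends of $\cM$, we look at the band where the last $\hbar$ units of escaping energy begin. The next lemma says that instantons are irreducible there, in a way that is uniform in $Z$.

\begin{lemma}\label{lem:band}
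There are constants $T<R_0$ and $d$, depending only on the models, $\alpha$, and $\kappa$, with the following property. For each model $N$, the space of gauge classes of irreducible connections on $[-T,T]\times N$ contains open sets $O_1,\dots,O_d$ such that:
\begin{enumerate}
\item the base point bundle is trivial over each $O_j$;
\item if $A$ is an instanton on $[-R_0,\infty)\times N$ with limit $\theta$, total energy at most $\kappa$, and energy exactly $\hbar$ on $[0,\infty)\times N$, then its restriction to $[-T,T]\times N$ lies in some $O_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many models, so it suffices to treat one. Let $\mathcal T$ be the set of gauge classes of instantons on $\R\times N$ with limit $\theta$ at $+\infty$, total energy at most $\kappa$, and energy exactly $\hbar$ on $[0,\infty)\times N$. By (G2), any sequence in $\mathcal T$ has a subsequence converging in $C^\infty_{\mathrm{loc}}$. By (G3), the limit still has limit $\theta$ and energy $\hbar$ on the positive half. So $\mathcal T$ is compact.

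Every element of $\mathcal T$ is irreducible. Otherwise its curvature would be a nonzero $L^2$ harmonic $2$-form on the cylinder, and there are none.

The spaces of parallel adjoint sections over $[-T,T]\times N$ are finite-dimensional and decrease with $T$. Hence each element of $\mathcal T$ is already irreducible on some band. Irreducibility is an open condition, so by compactness all large $T$ work for all of $\mathcal T$. The restrictions to such a band form a compact set of irreducible connections. Cover this set by finitely many trivializing open sets $O_j$.

If (2) failed for every $R_0$, there would be instantons on $[-R,\infty)\times N$, with $R\to\infty$, satisfying its hypotheses and restricting outside $\bigcup O_j$. By (G2) and (G3), a subsequence would converge to an element of $\mathcal T$. This is a contradiction.
\end{proof}

We also need a standard observation about covers of bounded multiplicity.

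\begin{lemma}\label{lem:cover}
Let $\mathbb E$ be a vector bundle over a manifold. Suppose that it is trivial over each member of a finite open cover in which no point lies in more than $n$ members. Then $w_2(\mathbb E)^n=0$.
\end{lemma}

\begin{proof}
Choose a subordinate partition of unity $\{\rho_i\}$. For a nonempty set $I$ of indices, let $V_I$ be the open set where every $\rho_i$ with $i\in I$ is positive and exceeds every $\rho_j$ with $j\notin I$. The sets $V_I$ with $|I|\le n$ cover the manifold, each lies in a member of the cover, and those with the same $|I|$ are disjoint. Grouping them by $|I|$ gives a cover by $n$ open sets, on each of which $w_2(\mathbb E)$ vanishes. Its $n$-th power is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Put $n_0=d\lfloor\kappa/\hbar\rfloor$ and $C=2n_0$. This constant is independent of $(Z,S)$. Suppose the inequality fails. The signatures are even, so Lemma~\ref{lem:dim} shows that $\cM$ has expected dimension $2n+1$ with $n\ge n_0$. Choose the metric as in (G4).

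List the ends of $Z$ as $[0,\infty)\times N_i$. Choose $R\ge R_0$ so that each of the finitely many reducibles has energy less than $\hbar$ on each $[R,\infty)\times N_i$. Define open subsets of $\cM$ by
\[
\mathcal U_i=\bigl\{A:\cE\bigl(A|_{[R,\infty)\times N_i}\bigr)>\hbar\bigr\},
\qquad \mathcal U=\bigcup_i\mathcal U_i.
\]
The closure of $\mathcal U$ contains no reducibles. The complement $\cM\setminus\mathcal U$ is compact: (G2) gives local convergence of a subsequence, and (G3) gives uniform decay on all the ends.

We claim that $w_2(\mathbb E)^{n}$ vanishes on $\mathcal U$. For $A\in\mathcal U_i$, let $t_i(A)>R$ be the number such that $A$ has energy $\hbar$ on $[t_i(A),\infty)\times N_i$. By unique continuation, the curvature of $A$ vanishes on no open set. So $t_i(A)$ is unique and depends continuously on $A$.

Restrict $A$ to the band $[t_i(A)-T,t_i(A)+T]\times N_i$ and translate. By Lemma~\ref{lem:band}, this defines a continuous map
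\[
r_i:\mathcal U_i\to O_1\cup\dots\cup O_d.
\]
Parallel transport from the base point of $Z$ out along the $i$-th end identifies $\mathbb E|_{\mathcal U_i}$ with the pullback of the base point bundle of the band. Thus $\mathbb E$ is trivial over each $r_i^{-1}(O_j)$.

An instanton in $\cM$ has total energy $\kappa$, so it belongs to at most $\lfloor\kappa/\hbar\rfloor$ of the sets $\mathcal U_i$. It therefore belongs to at most $n_0\le n$ of the sets $r_i^{-1}(O_j)$. Lemma~\ref{lem:cover} proves the claim.

Now perturb near the reducibles as in (G4), away from $\mathcal U$, and remove their open cone neighborhoods. The result is a $(2n+1)$-manifold that is compact outside $\mathcal U$. Truncate it at a large regular value of a proper nonnegative function. We obtain a compact manifold carrying $\mathbb E$, whose boundary consists of an odd number of copies of $\C P^n$ and a closed manifold $H\subset\mathcal U$. The class $w_2(\mathbb E)^n$ evaluates to $1$ on each $\C P^n$ and to $0$ on $H$. Its value on the whole boundary must be zero, which is a contradiction.
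\end{proof}

\section{Signatures and satellite operators}

\subsection{Doubles and surgeries}

\begin{prop}\label{prop:surgery}
Fix finite sets $\cK$ and $\cY$, and a point $\omega\in S^1$ with $\Delta_K(\omega)\ne0$ for all $K\in\cK$. There is a constant $C$ such that, if $J$ is a connected sum of knots in $\cK$, $n\ge1$, and $S^3_{1/n}(J)$ bounds modulo $\cY$, then
\[
n\,\sigma_J(\omega)\ge-C.
\]
\end{prop}

\begin{proof}
Since $\sigma_J(1)=0$ and $\sigma_J(\bar\omega)=\sigma_J(\omega)$, we may assume that $\omega=e^{4\pi i\alpha}$ with $0<\alpha\le\frac14$. Take the boundary sum of $n$ copies of the given filling and apply Lemma~\ref{lem:sum}. This shows that $S^3_1(nJ)$ bounds modulo $\cY$.

The trace of $(+1)$-surgery, turned upside down and with its orientation reversed, is a negative cobordism from $S^3_1(nJ)$ to $S^3$. After gluing it on, the knot $nJ\subset S^3$ bounds the core of the $2$-handle, a disk of self-intersection $-1$.

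Attach $3$-handles along spheres exhibiting $nJ$ as a connected sum of knots in $\cK$, and extend the disk over each handle by a band. We obtain a connected planar surface in a negative $4$-manifold, with one boundary pair $(S^3,K_i)$ for each summand. Apply Theorem~\ref{thm:ineq} with $s=1$ and $g=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:surgery}]
Choose $\omega$ with $\sigma_K(\omega)<0$, and let $\cK=\{K,K^r\}$. Consider the three sequences
\[
S^3_{1/2}(mK\#mK^r),\qquad S^3_{1/2n}(K\#K^r),\qquad S^3_{1/n}(K).
\]
By Proposition~\ref{prop:surgery}, only finitely many terms of each bound modulo any given finite set.

Each term also has a negative cobordism to $S^3$. Indeed, $1/n$-surgery on a knot is $(+1)$-surgery on $n$ parallel copies with zero linking numbers, and we may reverse its trace. So Lemma~\ref{lem:indep} applies to all three sequences. By \eqref{eq:cover}, the first two are the branched double covers of $\Wh(mK)$ and $\Wh_n(K)$.
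\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:stable} and~\ref{cor:finite}]
A knot has finite order in the algebraic concordance group exactly when its signature function vanishes \cite{JLevine}. So Corollary~\ref{cor:stable} follows from Theorem~\ref{thm:main}, applied to $K$ or to $-K$.

For Corollary~\ref{cor:finite}, let $\cK$ consist of a finite generating set for $G$, closed under inverses and reversal. The roots of the corresponding Alexander polynomials divide $S^1$ into finitely many arcs. Choose a point $\omega$ in each.

Let $J$ be a sum of knots in $\cK$ with both doubles slice. Then $\Wh(J)$ and $\Wh(-J)$ are slice. By \eqref{eq:cover} and Proposition~\ref{prop:surgery}, $|\sigma_J(\omega)|$ is bounded independently of $J$ at each chosen point. So only finitely many signature functions occur. Each comes from only finitely many algebraic concordance classes in the image of $G$, because a finitely generated abelian group has finite torsion subgroup.
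\end{proof}

\subsection{General patterns}
The cobordisms in the next proof are adapted from \cite{HP}.

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
After taking mirror images, assume that $\ell=\ell(P)>0$. Let $J=mT_{2,q}$, where $m\ge1$ and the odd integer $q\ge3$ will be chosen below. Put
\[
M_m=\Sigma_2(P(J))=Y_0(\eta_1\cup\eta_2;J).
\]
The knot $J$ can be unknotted by changing positive crossings. These changes are $(-1)$-surgeries on mutually unlinked curves that are null-homologous in $E(J)$. Performing them in one copy of $E(J)$ at a time gives negative cobordisms
\[
M_m\longrightarrow Y_0(\eta_1;J)\longrightarrow Y_0.
\]

Let $Y_1$ be the result of surgery on the framed knot $\eta_1\subset Y_0$, and let $\eta^*\subset Y_1$ be a meridian of $\eta_1$. Since $\ell\ne0$, the manifold $Y_1$ is a rational homology sphere. By the surgery description of infection, $Y_0(\eta_1;J)$ is obtained from $Y_1$ by surgery on $\eta^*\#J$ with rational framing $1/\ell>0$. Reversing the trace gives a negative cobordism from $Y_0(\eta_1;J)$ to $Y_1$, in which $\eta^*\#J$ bounds a disk of self-intersection $-1/\ell$.

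Attach $3$-handles and bands to split off $m$ copies of $(S^3,T_{2,q})$. Then attach a $2$-handle along $\eta^*\subset Y_1$ with a fixed framing of negative rational self-linking number $f$, and add its core to the surface. This replaces $Y_1$ by a rational homology sphere $Y_2$. We now have a connected planar surface bounded by the $m$ torus knots, whose self-intersection is the negative integer $-s=f-1/\ell$. Neither $s$ nor $Y_2$ depends on $m$ or $q$.

Choose $q>s$, and then choose $\alpha$ slightly larger than $1/4q$. We have $s\alpha<2$ and $\sigma_{T_{2,q}}(e^{4\pi i\alpha})=-2$. If $M_m$ bounds modulo a finite set $\cY$, then Theorem~\ref{thm:ineq}, applied with $\cY\cup\{Y_2\}$, gives $2m\le C$. So Lemma~\ref{lem:indep} applies to the sequence $M_m$.
\end{proof}

\section{Distinct disks with isotopic doubles}

Let $P$ be an unknotted pattern and $D$ a slice disk. The closed tubular neighborhood of $D$ is a $4$-ball, and $P(\partial D)$ is unknotted in its boundary. The satellite disk $P(D)$ of \cite{GHKP} is the trivial disk that it bounds in this ball. Theorem~\ref{thm:disks} will reduce to the following three-dimensional fact.

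\begin{lemma}\label{lem:span}
Let $P\subset S^3$ be an unknot, and let $\eta$ be a knot in its complement with linking number zero. Divide $\eta$ into two arcs $a,a'$ running from $p_0$ to $p_1$. If $\Delta$ and $\Delta'$ are spanning disks for $P$ that miss $a$ and $a'$ respectively, then they are isotopic in $S^3\setminus\{p_0,p_1\}$.
\end{lemma}

\begin{proof}
Choose an ambient isotopy $\phi_t$ of $S^3$ that fixes $P$ pointwise and carries $\Delta'$ to $\Delta$. Following it by an isotopy supported off $\Delta$, arrange that $\phi_1(p_i)=p_i$. Then $x_i(t)=\phi_t(p_i)$ is a loop in $S^3\setminus P$. The track of $a'$ shows that $x_1-x_0$ is homologous to
\[
\phi_1(a')-a'=\bigl(\phi_1(a')-a\bigr)+(a-a').
\]
The first cycle on the right misses $\Delta$, and the second is $\eta$. Both have linking number zero with $P$, so $x_0$ and $x_1$ have the same linking number with $P$.

Follow $\phi_t$ by a suitable number of full rotations of $S^3$ about $P$, so that both linking numbers become zero. The space of ordered pairs of distinct points in $S^3\setminus P$ has fundamental group $\Z^2$, and the loop $(x_0,x_1)$ is now null-homotopic in it. By parametrized isotopy extension, we can deform $\phi_t$ rel endpoints to an isotopy that also fixes $p_0$ and $p_1$.
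\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disks}]
Put $K=\partial D$. Let $X$ be a regular neighborhood of the union of $D$, the sphere, and the arc guiding the tube. Spheres in $B^4$ have trivial normal bundle, so
\[
X\cong(D^2\times D^2)\,\natural\,(S^2\times D^2).
\]
Within $X$, the disk $D$ is the push-in of a disk $\delta\subset\partial X$ spanning $K$. The disk $D'$ is the push-in of a disk $\delta'\subset\partial X$, obtained by tubing a parallel copy of $\delta$ to $S^2\times\{pt\}$. We may take $\delta\cup\delta'$ to be an embedded sphere with equator $K$.

An open product neighborhood of this sphere in $\partial X$ can be identified with $S^3\setminus\{p_0,p_1\}$. Under this identification $K$ is an unknot, and $p_0,p_1$ lie on the core $\eta$ of the complementary solid torus. The two points divide $\eta$ into arcs $a$ and $a'$, whose complements are ball neighborhoods of $\delta$ and $\delta'$ respectively.

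The satellite of a trivial disk is trivial. Hence $P(D)$ is the push-in of a spanning disk for $P(K)$ in $S^3\setminus a$, and $P(D')$ is the push-in of one in $S^3\setminus a'$. The linking number of $P(K)$ with $\eta$ is the winding number, which is zero. By Lemma~\ref{lem:span}, the two spanning disks are isotopic in $\partial X$. So $P(D)$ and $P(D')$ are isotopic.

For the counterexamples, write $\Lambda=\Q[t^{\pm1}]$, and let $\mathcal A(\,\cdot\,)$ denote the rational Alexander module of a complement. For a $2$-knot $\Sigma$ we have $\mathcal A(D\#\Sigma)=\mathcal A(D)\oplus\mathcal A(\Sigma)$. So the connected sums of any slice disk $D$ with $j$ spun trefoils, for $j\ge0$, are pairwise non-isotopic. By the first part, they all have the same Whitehead double.

It remains to give an example that does not come from local knotting. Let $D$ be the ribbon disk for $K=m(9_{46})$ from \cite[\S2.1]{GHKP}, with group
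\[
\langle\mu,u\mid \mu u^2\mu^{-1}=u\rangle,
\]
where $\mu$ is a meridian. Then $\mathcal A(D)=\Lambda/(2t-1)$ is generated by $u$, and $\mathcal A(K)$ maps onto it.

Add a split unknotted sphere with meridian $x$, and put $y=x\mu^{-1}$. Form $D'$ by tubing $D$ to this sphere along an arc representing $w=y^2u$. The tube imposes the relation $x=w\mu w^{-1}$. In the Alexander module this reads $y=(1-t)(2y+u)$, that is,
\[
(2t-1)y=(1-t)u=\tfrac12u.
\]
Thus $\mathcal A(D')\cong\Lambda/(2t-1)^2$. The image of $\mathcal A(K)$ is the submodule generated by $u$, which is not a direct summand.

Whether the image of $\mathcal A(K)$ is a direct summand is unaffected by connected sum with a $2$-knot. So $D\#\Sigma$ and $D'\#\Sigma'$ are not isotopic for any $2$-knots $\Sigma,\Sigma'$, although $\Wh(D)$ and $\Wh(D')$ are isotopic.
\end{proof}

\end{document}
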